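\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{plain}
\newtheorem*{bigtheo}{Theorem}
\newtheorem*{hypo}{Hypothesis}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fB}{\mathfrak{B}}
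\newcommand{\bO}{\mathbf{O}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bom}{\boldsymbol{\omega}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\tri}{\mathrm{tri}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\colim}{colim}

\title{Classicality modulo $p$ in irregular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a companion forms theorem in every rank. An automorphic mod $p$ Galois
representation with large image occurs in the mod $p$ coherent cohomology of a compact
unitary Shimura variety, at level prime to $p$, in every weight in which it has a
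crystalline lift at $p$, under the usual hypotheses of potential diagonalizability. The
signature is arbitrary and the weight may be irregular. The proof rests on a classicality
criterion for points of the patched eigenvariety, obtained by making the geometric Sen
theory of Pan and Rodr\'iguez Camargo uniform in the tame level.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

By a theorem of Coleman \cite{Co}, slope less than $k-1$ forces an overconvergent
eigenform of weight $k$ to be classical. Kassaei \cite{Ka}, building on Buzzard \cite{Bu},
found a proof by analytic continuation, and Bijakowski \cite{Bi} carried this method to
unramified PEL Shimura varieties of types (A) and (C); see also \cite{BP}. For a unitary
group of signature $(a,b)$ over a field of degree $f$, his condition is
$v(a_p)+fab<\inf(k_a+l_b)$. It never holds in an \emph{irregular} weight, that is, when
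two Hodge--Tate weights coincide. Nor should one expect a slope criterion there, since
ordinary forms of weight one need not be classical. What governs classicality in these
weights is the Galois representation at $p$. In characteristic zero, criteria of this kind
are due to Buzzard--Taylor \cite{BT} and Pan \cite{Pa} in weight one, and to
Boxer--Calegari--Gee--Pilloni \cite{BCGP} for ordinary Siegel forms of weight two.

Modulo $p$ the question is of a different nature, because eigenclasses of irregular weight
need not lift to characteristic zero. Gross \cite{Gr} and Coleman--Voloch \cite{CV} showed
that a modular representation which is unramified at $p$ comes from a Katz form of weight
one. For Hilbert modular forms, see Gee--Kassaei \cite{GK} and the conjecture of
Diamond--Sasaki \cite{DS}, which predicts the weights in terms of crystalline lifts. Such
statements supply the residual modularity required by the method of Calegari--Geraghty
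\cite{CG}. The passage from regular to irregular weight in higher rank is singled out as
an unsolved problem in \cite[\S1.2]{BCGP}. The recent paper \cite{So}, on Picard modular
forms, concerns the opposite implication. We solve the problem for Kottwitz's unitary
Shimura varieties, in any rank and any signature.

Let $F=F^+\mathcal K$ be a CM field, with $\mathcal K$ imaginary quadratic, and let $G$ be
the unitary similitude group of a division algebra of dimension $n^2$ over $F$ (see
\ref{data}). Let $p=u\bar u$ be split in $\mathcal K$ and unramified for $G$. Write
$\fX_K$ for the smooth model at level $K=K^pG(\Z_p)$, and $\omega^\kappa$ for the
automorphic vector bundle of weight $\kappa$. The Hodge--Tate weights attached to $\kappa$
are the integers $\kappa_{\tau,i}+1-i$. At an embedding $\tau$ of signature $(a,b)$, up to
$\min(a,b)$ values may occur twice.

\begin{bigtheo}
Assume $p>2(n+1)$. Let $\rb:G_F\to\GL_n(\overline{\mathbb F}_p)$ have large image (see
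\ref{galois}). Assume that $\rb$ comes from a cohomological automorphic representation of
$G$ whose Galois representation is potentially diagonalizable above $p$. Let $\kappa$ be
any weight. If for every $v\mid u$ the restriction $\rb|_{G_{F_v}}$ has a potentially
diagonalizable crystalline lift with Hodge--Tate weights $(\kappa_{\tau,i}+1-i)$, then
$$H^*(\fX_K\otimes\overline{\mathbb F}_p,\omega^\kappa)_\fm\neq0$$
for some $K^p$ and some maximal ideal $\fm$ attached to $\rb$.
\end{bigtheo}

Ordinary crystalline lifts and lifts in the Fontaine--Laffaille range are potentially
diagonalizable \cite[Lemma 1.4.3]{BLGGT}. For regular $\kappa$ the theorem is essentially
the change of weight theorem of \cite{BLGGT}, which is proved by constructing a global
lift. For irregular $\kappa$ the relevant deformation space has negative expected
dimension, and no global lift is available. We use instead the patched eigenvariety, which
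does see local lifts, and prove the following classicality criterion for its points.

\begin{bigtheo}
Let $\fm$ be a maximal ideal with large image, occurring in regular weight at level $K$.
If a generic crystalline representation with Hodge--Tate weights $(\kappa_{\tau,i}+1-i)$,
with one of its refinements, lies on the patched eigenvariety of $(K^p,\fm)$, then
$H^*(\fX_K\otimes\overline{\mathbb F}_p,\omega^\kappa)_\fm\neq0$.
\end{bigtheo}

This is Theorem \ref{main}. It has no condition on the slope, and it preserves the level.

The proof is by contradiction. If $\fm$ does not occur in weight $\kappa$, then it does not
occur at any Taylor--Wiles level. The covers defined by these levels are \'etale over the
integral model. From this we deduce that the estimates of geometric Sen theory
\cite{Pa,RC} hold on all of them with the same constants, so that the sheaves of locally
analytic functions can be patched. The patched representation then inherits a horizontal
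action of the centre of the enveloping algebra of a Levi subgroup. With this action and a
Clifford module we build an operator $\partial$ of square zero. A computation with
$\cD$-modules shows that the homology of $\partial$ is made of patched classical
cohomology, so $\partial$ is exact at the given point. On the other hand $\partial$ can be
written in terms of Sen operators, and the Hodge--Tate property of the lift yields a
non-zero homology class.

The principle that the Sen operator detects classicality is Pan's, and its formulation
through Beilinson--Bernstein localization is taken from \cite{Pi,BCGP}. The identification
of horizontal operators with partial Sen operators appears for Hilbert modular varieties
in \cite{JP}. The operator $\partial$ combines Soergel's antidominant projective module
\cite{Soe} with Eisenbud's matrix factorizations \cite{Ei}. Patching by ultrafilters is
due to Scholze \cite{Sc2}, and the patched eigenvariety to Breuil--Hellmann--Schraen
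\cite{BHS1}.

\begin{rema}
The argument does not determine the cohomological degree in which $\fm$ occurs, and says
nothing about the converse implication. We use the properness of the Shimura variety, so
the Siegel threefold of \cite{BCGP} is not itself covered.
\end{rema}

\begin{rema}
Potential diagonalizability serves only to place the lift on the patched eigenvariety.
Corollary \ref{crit} reduces this step to a question in regular weight.
\end{rema}

Section \ref{prelim} contains the uniform estimates, the computation with $\cD$-modules,
and the local Galois theory. Section \ref{shimura} introduces the Shimura varieties and
the patching data. The second theorem is proved in Section \ref{class}, and the first is
deduced from it in Section \ref{pd}.

\section{Preliminaries}\label{prelim}

Let $E/\Q_p$ be a finite extension, enlarged whenever necessary, with ring of integers $O$
and residue field $k$. Put $C=\mathbb C_p$ and $\Gamma=\mathrm{Gal}(\overline\Q_p/E)$.
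Scalars are extended to $C$ from $E$. The cyclotomic character $\varepsilon$ has
Hodge--Tate--Sen weight $1$. ``Uniformly'' always means independently of the index $N$.

\subsection{\'Etale covers}

We start with a variant of Fujita's vanishing theorem, with the proof of \cite{Fu}.

\begin{lemm}\label{fujita}
Let $Y$ be smooth and projective over $k$, $\cA$ an ample line bundle and $\mathcal F$ a
coherent sheaf. There is $m_0$ such that
$H^i(Y,\mathcal F\otimes\cA^m\otimes\cV)=0$ for all $i>0$, all $m\geq m_0$ and all vector
bundles $\cV$ with $\mathrm{Fr}^*\cV\simeq\cV$.
\end{lemm}

\begin{proof}
We use descending induction on $i$, for all $\mathcal F$ at once. Let $\Omega$ be the
canonical bundle. Since $\mathcal F$ is a quotient of a sum of sheaves
$\Omega\otimes\cA^{-a}$, it suffices to treat $\mathcal F=\Omega$. Apply the induction
hypothesis to the kernel of the surjective trace $\mathrm{Fr}_*\Omega\to\Omega$. For $m$
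large, independently of $\cV$, we get a surjection
$H^i(\Omega\otimes\cA^{pm}\otimes\cV)\to H^i(\Omega\otimes\cA^m\otimes\cV)$. Iterate, and
conclude by Serre vanishing.
\end{proof}

Let $\fX$ be smooth and projective over $O$, with generic fibre $X$. Let
$f_N:\fX_N\to\fX$ be a sequence of finite \'etale covers, and let a finite group $\Delta_N$
act freely on $\fX_N$ over $\fX$. Let $V=\mathrm{Spa}(A)$ be a reduced affinoid with a map
to $X$, and put $A_N=\cO(V\times_XX_N)$.

\begin{prop}\label{unifproj}
There are $A$-linear $\Delta_N$-equivariant maps $A_N\to A[\Delta_N]^{m_N}\to A_N$ with
composite the identity, which are uniformly bounded at all points of $V$. There are also
uniformly bounded $\theta_N\in A_N$ with $\sum_{\gamma\in\Delta_N}\gamma\theta_N=1$.
\end{prop}

\begin{proof}
Put $\cV_N=f_{N*}\cO$ and fix an ample $\cA$ on $\fX$. The reductions of
$\cV_N\boxtimes\cV_N^\vee$ and of the kernel of the trace $\cV_N\to\cV_N^{\Delta_N}$ come
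from \'etale $\mathbb F_p$-local systems, so they are invariant under Frobenius. Apply Lemma
\ref{fujita} to the ideal of the diagonal of $\fX\times\fX$ and to $\cO_\fX$, and then
Nakayama's lemma. We find $m$, independent of $N$, such that every
$\sigma\in H^0(\fX,\cA^{2m})$ is the trace of a section of $\cV_N\otimes\cA^{2m}$ and
satisfies
$$\sigma\cdot\mathrm{id}_{\cV_N}=\sum_ja_j\otimes b_j,\qquad
a_j\in H^0(\fX,\cV_N\otimes\cA^m),\quad b_j\in H^0(\fX,\cV_N^\vee\otimes\cA^m).$$
On $V$ write, once and for all, $1=\sum\sigma tt'$ with $t,t'\in\cA^{-m}(V)$. This gives
$\theta_N$. It also gives uniformly bounded maps $\beta:A_N\to A^{m_N}$ and
$\alpha:A^{m_N}\to A_N$ with $\alpha\beta=\mathrm{id}$. The required maps are
$x\mapsto\sum_\gamma[\gamma]\beta(\gamma^{-1}x)$ and
$[\gamma]y\mapsto\gamma(\theta_N\alpha(y))$.
\end{proof}

For a Banach $A$-module $B$ we give $A_N\otimes_AB$ the norm induced from
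$B[\Delta_N]^{m_N}$. When $B$ is a space of sections above $V$, with a supremum or an
analytic norm, this is uniformly equivalent to the corresponding norm on the cover.

\subsection{Ultraproducts}

Fix a non-principal ultrafilter on $\mathbb N$; limits in $N$ are taken along it. Let
$\Delta=\Z_p^s$, with basis $(\gamma_i)$. Assume that $\Delta_N=\prod_i\Z/p^{e_{N,i}}$
with $e_{N,i}\geq N$, and fix a continuous character $\chi:\Delta\to O^\times$.

\begin{defi}
Let $(B_N)$ be Banach spaces with isometric actions of $\Delta_N$. We denote by
$\Phi(B_N)$ the space of bounded sequences $(b_N)$ such that
$|\gamma_ib_N-\chi(\gamma_i)b_N|\to0$ for all $i$, modulo the sequences with
$|b_N|\to0$.
\end{defi}

Without the condition on the $\gamma_i$ this is the Banach ultraproduct. Let $\bC$ be the
Banach ultrapower of $C$; it is a complete algebraically closed field. By the ultrametric
inequality, taking the coefficient of $1\in\Delta_N$ identifies $\Phi(B_N[\Delta_N])$ with
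the ultraproduct of the $B_N$.

\begin{prop}\label{exact}
In the setting of Proposition \ref{unifproj}, let $(B_h^\bullet)_{h\in\mathbb N}$ be an
inductive system of complexes of Banach $A$-modules, with continuous maps. If
$\colim_hB_h^\bullet$ is exact, then so is $\colim_h\Phi(A_N\otimes_AB_h^\bullet)$.
\end{prop}

\begin{proof}
This complex is a direct summand of the colimit of the ultraproducts of the
$(B_h^\bullet)^{m_N}$, so we treat the latter. Let $Z\subset B_h^j$ be the space of
cocycles. It is the union over $h'$ of the images of the Banach spaces
$\{(y,z)\in Z\times B_{h'}^{j-1}:y=dz\text{ in }B^j_{h'}\}$. By the Baire and open mapping
theorems, there are $h'$ and $c$ such that every $y\in Z$ has a primitive in
$B_{h'}^{j-1}$ of norm at most $c|y|$. The same $h'$ and $c$ work for $Z^{m_N}$.

Now let $(y_N)$ be bounded with $dy_N\to0$. At a later stage $dy_N=dy'_N$ with
$y'_N\to0$. At a still later stage $y_N-y_N'=dz_N$ with $(z_N)$ bounded.
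\end{proof}

We call $(B_N)$ \emph{induced} if
$\mathrm{id}=\sum_{\gamma\in\Delta_N}\gamma\phi_N\gamma^{-1}$ for uniformly bounded
endomorphisms $\phi_N$. This holds for $(A_N\otimes_AB)$, with $\phi_N=\theta_N$. It is
inherited by the images of uniformly bounded equivariant projectors.

\begin{lemm}\label{split}
Let $D_N^\bullet$ be $\Delta_N$-equivariant complexes of $C$-Banach spaces of countable
type, in a fixed finite range of degrees, with induced terms and uniformly bounded
differentials. Assume that they are exact outside degree $d$, and that every coboundary $y$
has a primitive of norm at most $c|y|$, with $c$ uniform. Then $D_N^\bullet$ is the direct
sum of $H^d(D_N^\bullet)[-d]$ and a contractible complex, with equivariant and uniformly
bounded projectors and homotopies.
\end{lemm}

\begin{proof}
A closed subspace of a Banach space of countable type is the image of a projector of norm
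at most $2$. If $\sigma$ is a section of an equivariant surjection onto an induced space,
then $\sum\gamma\sigma\phi_N\gamma^{-1}$ is an equivariant section. Retractions onto
induced subspaces are made equivariant in the same way. We can therefore split the complex
step by step from its two ends.
\end{proof}

\subsection{Differential operators on flag varieties}\label{dmod}

Let $\Sigma$ be a finite set and $\mathbf G=\GL_1\times\prod_{\tau\in\Sigma}\GL_n$ over
$E$. Let $B$ and $B^-$ be the upper and lower triangular Borel subgroups, $T$ the diagonal
torus, $L=\GL_1\times\prod_\tau(\GL_{a_\tau}\times\GL_{b_\tau})$, and $P=LB^-$. Gothic
letters denote Lie algebras, and $\mathfrak u$, $\fn$ are the nilpotent radicals of
$\mathfrak b$, $\mathfrak p$. For a weight $\kappa=(\kappa_0,(\kappa_{\tau,i}))$ put
$$\nu(\kappa)_{\tau,i}=\kappa_{\tau,i}+1-i.$$
Let $x_{\tau,i}\in\mathrm{Sym}(\mathfrak t)$ be the function
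$\kappa\mapsto\nu(\kappa)_{\tau,i}$. The centres $Z(\fg)\subset Z(\fl)$ of the enveloping
algebras consist of the polynomials in $\kappa_0$ and the $x_{\tau,i}$ invariant under the
respective Weyl groups.

Let $\kappa$ be $L$-dominant. Then $\nu(\kappa)_\tau$ is strictly decreasing on each of the
two blocks. Hence $Z(\fl)\to\mathrm{Sym}(\mathfrak t)$ is \'etale at $\kappa$, and the
elements
$$t_{\tau,i}=x_{\tau,i}-\nu(\kappa)_{\tau,i}$$
act on the generalized $\kappa$-eigenspace $H_\kappa$ of any $Z(\fl)$-module $H$. Let
$\lambda$ be the weight such that $\lambda_0=\kappa_0$ and each $\nu(\lambda)_\tau$ is the
non-increasing rearrangement of $\nu(\kappa)_\tau$.

On $\Fl=\mathbf G/P$, let $\fn^0\subset\fg^0=\cO\otimes\fg$ be the bundle of nilpotent
radicals of the stabilizers. Let $\cD$ be the enveloping algebra of the Lie algebroid
$\fg^0/\fn^0$. The algebra $Z(\fl)$ maps to the centre of $\cD$; its action is called
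\emph{horizontal}. The equivariant bundle $\cE_\kappa$, whose fibre is the irreducible
representation of $L$ of highest weight $\kappa$, is a $\cD$-module. Put
$\Loc=\cD\otimes^{\mathbb L}_{U(\fg)}-$.

On $Y=\mathbf G/B^-$ we define $\cD_Y$, $\cO(\kappa)$ and $\Loc_Y$ in the same way; there
$\mathrm{Sym}(\mathfrak t)$ is central. For the projection $\varpi:Y\to\Fl$, the theorems
of Borel--Weil and Beilinson--Bernstein, applied along the fibres, give
$R\varpi_*\cO(\kappa)=\cE_\kappa$ and
$R\varpi_*\cD_Y=\cD\otimes_{Z(\fl)}\mathrm{Sym}(\mathfrak t)$. Consequently
\begin{equation}\label{push}
R\varpi_*\big(\Loc_Y(\mathsf M)_\kappa\big)=\Loc(\mathsf M)_\kappa
\end{equation}
for every finitely generated $Z(\fg)$-finite module $\mathsf M$.

Write $\mathsf M(\lambda')$ for the Verma module of highest weight $\lambda'$. Let
$\mathbb S\ne0$ be a finite-dimensional space with anticommuting endomorphisms
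$c_{\tau,i}$ of square $1$, and put
$$\partial=\sum_{\tau,i}t_{\tau,i}\otimes c_{\tau,i}.$$

\begin{prop}\label{clifford}
There is a $(\fg,B)$-module $\mathsf P$ with the following properties.
\begin{enumerate}
\item It contains $\mathsf M(\lambda)$, and the quotient has a finite filtration by modules
$\mathsf M(\lambda')$, where $\lambda'\ne\lambda$, $\lambda'_0=\lambda_0$, and
$\nu(\lambda')$ is a rearrangement of $\nu(\lambda)$.
\item The complex $\Xi=\Loc_Y(\mathsf P)_\kappa$ is a sheaf in degree $0$.
\item On $\Xi\otimes\mathbb S$ we have $\partial^2=0$, and
$\ker\partial/\operatorname{im}\partial$ is a finite direct sum of copies of
$\cO(\kappa)$, as a $B$-equivariant $\cD_Y$-module.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\lambda_*$ be the weight with $\lambda_{*,0}=\kappa_0$ and $\nu(\lambda_*)=0$. We
first study $\Xi_*=\Loc_Y(\mathsf M(\lambda_*))$ and
$\partial_*=\sum x_{\tau,i}\otimes c_{\tau,i}$.

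The graded algebra of $\cD_Y$ is the algebra of functions on the smooth variety
$\widetilde\fg=\{(\mathfrak b',\xi):\xi\in\mathfrak b'\}$. The standard complex computing
$\Xi_*$ has as graded complex the Koszul complex of the linear equations $f_1,\dots,f_b$
of $\mathfrak u$ in $\fg$, where $b=\dim\mathfrak b$. Their zero locus
$Z\subset\widetilde\fg$ has dimension $\dim\mathfrak u$ above each Bruhat cell. So the
$f_j$ form a regular sequence, $\Xi_*$ is a sheaf, and $\mathrm{gr}\,\Xi_*=\cO_Z$.

The symmetric polynomials in $(x_{\tau,i})_i$ without constant term lie in $Z(\fg)$ and
kill $\Xi_*$. Thus the $x_{\tau,i}$ are nilpotent on $\Xi_*$, and
$\partial_*^2=\sum x_{\tau,i}^2=0$. On $\widetilde\fg$ the symbol $\sigma$ of $\partial_*$
satisfies $\sigma^2=Q$, where $Q=\sum_\tau\mathrm{tr}(\xi_\tau^2)$.

We claim that $\sigma$ is exact on $\cO_Z\otimes\mathbb S$ at every point with $\xi\neq0$.
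Write $Q=\sum l_jf_j$ with linear forms $l_j$ on $\fg$. The differential of $Q$ on $\fg$
is non-zero at $\xi$, so some $l_j(\xi)$ is non-zero, say $l_1(\xi)$. Locally, then,
$\cO_Z=\cO'/Q$, where $\cO'=\cO_{\widetilde\fg}/(f_2,\dots,f_b)$ and $Q$ is not a zero
divisor in $\cO'$. In particular $\sigma$ is injective on $\cO'\otimes\mathbb S$. So
$\sigma v=Qw$ implies $v=\sigma w$, which proves the claim.

The homology of $\sigma$ is therefore supported on $\xi=0$, and vanishes in large degrees.
It follows that the homology $\mathcal H$ of $\partial_*$ is $\cO_Y$-coherent. The
$x_{\tau,i}$ kill $\mathcal H$, because
$\partial_*c_{\tau,i}+c_{\tau,i}\partial_*=2x_{\tau,i}$. So
$\mathcal H\otimes\cO(-\lambda_*)$ is a vector bundle with integrable connection on $Y$,
hence trivial. The group $B$ acts on its horizontal sections with zero differential, hence
trivially.

Finally let $V$ be the irreducible representation of $\mathbf G$ with extremal weight
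$\kappa-\lambda_*$. Let $\mathsf P$ be the summand of $\mathsf M(\lambda_*)\otimes V$ with
the generalized infinitesimal character of $\mathsf M(\lambda)$. The usual Verma filtration
gives (1). The sheaf $\Loc_Y(\mathsf M(\lambda_*)\otimes V)=\Xi_*\otimes V$ is filtered by
the $\Xi_*\otimes\cO(\eta)$, where $\eta$ runs through the weights of $V$. Only
$\eta=\kappa-\lambda_*$ contributes to the generalized $\kappa$-eigenspace, and it has
multiplicity one. Hence $\Xi=\Xi_*\otimes\cO(\kappa-\lambda_*)$, with $\partial$ induced
by $\partial_*$. This gives (2) and (3).
\end{proof}

\subsection{The trianguline variety}

Consider finitely many $p$-adic fields $F_v$, with residue cardinalities $q_v$, and
representations $\bar r_v:G_{F_v}\to\GL_n(k)$. Let $\Sigma$ be the set of embeddings of
the $F_v$ in $E$. We take products over $v$ and mostly drop the index $v$.

The trianguline variety $X_\tri$ is the Zariski closure of the set $X_\tri^{\rm reg}$ of
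pairs $(r,\delta)$, where $r$ lifts $\bar r$ and is trianguline with regular parameter
$\delta$. By \cite[Th\'eor\`eme 2.6]{BHS1} and its proof, $X_\tri^{\rm reg}$ is Zariski open
and smooth over the weight space, and the triangulation extends over its completed local
rings.

Let $r$ be a crystalline lift with weights $\nu_{\tau,1}\geq\dots\geq\nu_{\tau,n}$. Each
ordering $\varphi_1,\dots,\varphi_n$ of the eigenvalues of the linearized Frobenius gives
a \emph{refinement} $\delta=(\mathrm{unr}(\varphi_i)\prod_\tau\tau^{\nu_{\tau,i}})_i$.

\begin{defi}
We say that $r$ is \emph{$\varphi$-generic} if $\varphi_i/\varphi_j\neq q_v$ for all $i,j$
and Frobenius has distinct eigenvalues on every $\bigwedge^iD_{\rm cris}(r)$. We say that
$r$ is \emph{generic} if moreover every Frobenius-stable flag is in general position with
respect to the Hodge filtration at every $\tau$.
\end{defi}

The space of crystalline lifts of fixed weights, regular or not, is smooth over the moduli
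of filtered $\varphi$-modules \cite[\S3.3]{Ki}. So both conditions are Zariski open and
dense in it.

\begin{lemm}\label{local}
Let $r$ be generic and let $\delta$ be a refinement of $r$.
\begin{enumerate}
\item The point $(r,\delta)$ lies in $X_\tri^{\rm reg}$.
\item If $\delta'\neq\delta$ is obtained by rearranging the weights while keeping the
$\varphi_i$ in place, then $(r,\delta')\notin X_\tri$.
\item Assume that each weight has multiplicity at most $2$. Let $A$ be an Artinian quotient
of the local ring at $(r,\delta)$ over which the weights of the parameter are constant.
Then the Sen operator $\Theta_\tau\in M_n(A\otimes C)$ is conjugate to a block diagonal
matrix. It has a block $(h)$ for each simple weight $h$, and a block
$\left(\begin{smallmatrix}h&\beta\\0&h\end{smallmatrix}\right)$ with
$\beta\in\fm_A\otimes C$ for each double weight $h$.
\end{enumerate}
\end{lemm}

\begin{proof}
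A stable flag in general position defines a triangulation with parameter $\delta$, which
gives (1).

The existence of a non-zero map
$\mathcal R(\delta'_1\cdots\delta'_i)\to\bigwedge^iD_{\rm rig}(r)$ of
$(\varphi,\Gamma)$-modules is a closed condition \cite{KPX}, so it holds on all of
$X_\tri$. If $\delta'$ has weights $\nu'$, such a map puts the eigenline of
$\varphi_1\cdots\varphi_i$ in $\mathrm{Fil}^{-(\nu'_{\tau,1}+\dots+\nu'_{\tau,i})}$. By
general position, $\sum_{j\leq i}\nu'_{\tau,j}\geq\sum_{j\leq i}\nu_{\tau,j}$ for all $i$
and $\tau$. This forces $\nu'=\nu$, proving (2).

Over $A$ the triangulation makes $\Theta_\tau$ triangular with diagonal $\nu_\tau$.
Decomposing into generalized eigenspaces gives the blocks in (3). The entries $\beta$
vanish modulo $\fm_A$ because $r$ is Hodge--Tate.
\end{proof}

\section{Unitary Shimura varieties}\label{shimura}

\subsection{Shimura data and modular forms}\label{data}

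Let $F=F^+\mathcal K$ be as in the introduction and $n\geq2$. Let $D$ be a central division
algebra of dimension $n^2$ over $F$ with an involution of the second kind, and let $G/\Q$
be the associated unitary similitude group \cite{Ko}. As in \cite{HT}, we assume that $D$
is split at the places not split over $F^+$, that it is split or division at the other
places, and that $G$ is quasi-split at the primes not split in $\mathcal K$. The signature
is arbitrary, but not definite everywhere.

Let $p=u\bar u>2(n+1)$ be split in $\mathcal K$ and unramified in $F$, with $D$ split above
$p$. Fix $\overline\Q\subset\overline\Q_p$ inducing $u$, and let $\Sigma$ be the set of
embeddings of $F$ over $\mathcal K$. Then
$G(\Q_p)=\Q_p^\times\times\prod_{v\mid u}\GL_n(F_v)$ and $G_E=\mathbf G$. Let
$K_p=G(\Z_p)$. Let $K_h$ be its principal congruence subgroups, $I$ its Iwahori subgroup,
and $I_1$ the pro-$p$ radical of $I$.

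For $K^p$ neat and $K=K^pK_p$, the Shimura variety $X_K$ has a smooth projective model
$\fX_K$ over $O$. Changes of tame level induce finite \'etale maps of these models. At
infinite level over $C$ we have the Hodge--Tate period map $\pi_{HT}:X_\infty\to\Fl$
\cite{Sc1,CS}. Here $\Fl$ is as in \ref{dmod}, viewed as an adic space over $E$, and
$(a_\tau,b_\tau)$ is the signature at $\tau$, suitably ordered. The dimension is
$d=\sum a_\tau b_\tau$.

For $L$-dominant $\kappa$, let $\omega^\kappa$ be the automorphic vector bundle such that
$$\pi_{HT}^*\cE_\kappa^\vee=\omega^\kappa\otimes\cO_{X_\infty}(j(\kappa)).$$
The Tate twist $j(\kappa)$ is $\sum_\tau\sum_{i\leq a_\tau}\kappa_{\tau,i}$ plus a function
of the central character of $\kappa$; for instance
$\pi_{HT}^*\fn^{0,\vee}=\Omega^1\otimes\cO_{X_\infty}(-1)$ \cite{RC}. We extend
$\omega^\kappa$ to $\fX_K$ using any integral form of the representation of $L$. Our
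results hold for every such choice.

\subsection{Galois representations}\label{galois}

An automorphic representation $\pi$ of $G$ has \emph{weight} $\lambda'$ if it contributes
to the cohomology of the local system $V_{\lambda'}^\vee$, where $V_{\lambda'}$ has highest
weight $\lambda'$. Let $\widetilde F$ be the Galois closure of $F$. For a representation
$\rho$ of $G_F$, let $\rho^\tau$ be the representation of $G_{\widetilde F}$ defined by
$\tau$. Put $W(\rho)=\bigotimes_\tau\bigwedge^{a_\tau}\rho^\tau$ and
$W=\bigotimes_\tau\bigwedge^{a_\tau}O^n$. We use the following known results.

\begin{itemize}
\item[(G1)] To $\pi$ is attached $\rho_\pi:G_F\to\GL_n(\overline\Q_p)$ with
$\rho_\pi^c\simeq\rho_\pi^\vee\varepsilon^{1-n}$. When $\rho_\pi$ is irreducible it is pure
and satisfies local-global compatibility above the primes split in $\mathcal K$. We
normalize it as in \cite{BHS1}, so that its weights above $u$ are $\nu(\lambda')$.
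\item[(G2)] A regular algebraic conjugate self-dual cuspidal representation of
$\GL_n(\mathbb A_F)$ which is square-integrable where $D$ ramifies comes from some $\pi$.
If it is unramified above $p$, one can take $\pi$ unramified at $p$. By twisting one can
prescribe $\lambda'_0$.
\item[(G3)] As a virtual representation of $G_{\widetilde F}$, the $\pi_f$-part of the
cohomology is a multiple of $\psi_\pi\otimes W(\rho_\pi)$ \cite{Ko}. Here $\psi_\pi$ is a
character of $G_{\mathcal K}$ given by the central character of $\pi$. Each
$g\in G_{\widetilde F}$, acting on the $\pi_f$-part, is killed by its characteristic
polynomial on $\psi_\pi\otimes W(\rho_\pi)$; this follows from the congruence relation
\cite{We} by density.
\end{itemize}

For (G1) and (G2) see \cite[\S VI.2]{HT} and \cite[Theorem 2.1.1]{BLGGT}; the comparison of
trace formulas in arbitrary signature is in \cite{CL,HL}.

We use the Hecke algebra over $O$ generated at the good primes split in $\mathcal K$. A
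maximal ideal $\fm$ is \emph{attached to} $\rb$ if it is the residual eigensystem of some
$\pi$ with $\rb_\pi\simeq\rb$.

\begin{hypo}
From now on $\rb$ has \emph{large image}: the image of $G_{\widetilde F}$ under
$(\rb^\tau)_{\tau\in\Sigma}$ contains $\prod_\tau\SL_n(\mathbb F_p)$.
\end{hypo}

For $F^+=\Q$ this simply says that the image of $\rb$ contains $\SL_n(\mathbb F_p)$.

\begin{lemm}\label{typic}
Let $\fm$ be attached to $\rb$. At any neat level $K'$, the cohomology $H^*(X_{K'},k)_\fm$
is concentrated in degree $d$. Let $\mathbb T$ be the Hecke algebra acting faithfully on
$H^d(X_{K'},O)_\fm$, and let $\rho_{\mathbb T}$, $\psi_{\mathbb T}$ interpolate the
$\rho_\pi$, $\psi_\pi$. Then $\mathbb T[G_{\widetilde F}]$ acts through the surjection
$$\psi_{\mathbb T}\otimes W(\rho_{\mathbb T}):\ \mathbb T[G_{\widetilde F}]\to
\End(W)\otimes\mathbb T.$$
\end{lemm}

\begin{proof}
Since $\SL_n(\mathbb F_p)$ is perfect, there are infinitely many totally split primes
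$\ell\equiv1\bmod p$ at which every $\rb^\tau(\mathrm{Frob}_\ell)$ has distinct
eigenvalues. At such a prime no ratio of two eigenvalues equals $\ell$. The first assertion
is then the vanishing theorem of \cite{YZ}, which extends \cite{CS}.

The map is onto because $W(\rb)$ is absolutely irreducible. Since the cohomology is
torsion-free, by (G3) it rem ains to show that each $\pi_f$-part is semisimple. We follow
Nekov\'a\v r's argument \cite{FN}. By \cite{Ma} and Goursat's lemma, the Zariski closure of
the image of $(\rho_\pi^\tau)_\tau$ contains $\prod\SL_n$. Let $\mathcal G$ be the Zariski
closure of the Galois group acting on the $\pi_f$-part. By (G3), an element of
$\mathcal G$ with distinct eigenvalues on $W$ is semisimple.

Suppose that the unipotent radical of $\mathcal G$ is non-trivial. Its Lie algebra is made
of subquotients of $\End(W)$, so it has a non-zero vector fixed by a maximal torus.
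Multiplying a general element of that torus by the exponential of this vector gives a
non-semisimple element with distinct eigenvalues on $W$. This is a contradiction.
\end{proof}

\subsection{Locally analytic functions}

Put $\widehat\cO=\pi_{HT*}\cO_{X_\infty}$. By \cite{Sc1,CS}, $\Fl$ has a basis $\fB$ of
affinoids $U$ with the following property. The preimage of $U$ is affinoid perfectoid, it
comes from an affinoid $V_h\subset X_{K^pK_h}$ for large $h$, and
$\colim\cO(V_h)\otimes C$ is dense in $\widehat\cO(U)$. We take $\fB$ stable under $K_p$,
finite intersections and rational subsets, with each member contained in a translate of the
big cell.

Write $B^h$ for the $K_h$-analytic vectors of a Banach representation $B$. Put
$\cO^\la(U)=\colim_h\widehat\cO(U)^h$ and
$\omega^{\kappa,\rm sm}(U)=\colim_h\omega^\kappa(V_h)\hot C$. We need two theorems of
Rodr\'iguez Camargo \cite[\S6]{RC}, which generalize \cite{Pa}. The bundle $\fn^0$ kills the
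locally analytic sections of $\cO_{X_\infty}$, so that $\cO^\la$ is a $\cD$-module. The
higher locally analytic vectors of $\cO_{X_\infty}$ vanish above small enough affinoids.

\begin{prop}\label{pan}
For $U\in\fB$, the following complexes are exact:
\begin{enumerate}
\item the augmented \v Cech complexes of $\cO^\la$ and $\omega^{\kappa,\rm sm}$ for a finite
covering of $U$ in $\fB$;
\item the Chevalley--Eilenberg complex
$0\to\omega^{\kappa,\rm sm}(U)(j(\kappa))\to
\big(\bigwedge^\bullet(\fg^0/\fn^0)^\vee\otimes\cE_\kappa^\vee\otimes\cO^\la\big)(U)$;
\item the complex of continuous cochains
$0\to\cO^\la(U)\to\colim_hC^\bullet\big(K_h,C^{\rm an}(K_h,\widehat\cO(U))\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
We recall the expansion of Berger--Colmez and Pan \cite[\S4.3]{Pa}; see also \cite{Ji}. Let
$P^u$ be the unipotent radical of $P$. The pullback of the $L$-torsor
$\mathbf G/P^u\to\Fl$ is the automorphic torsor, which comes from finite level. It is
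trivial on $\pi_{HT}^{-1}(U)$, hence by approximation on some $V_{h,C}$. A trivialization
on $V_{h,C}$ lifts $\pi_{HT}$ to a $K_h$-equivariant map to $\mathbf G/P^u$.

Above the big cell, $\mathbf G/P^u$ is open in an affine space, with coordinates $z_i$.
Since $\fn^0$ acts by zero, the $\partial/\partial z_i$ act on locally analytic functions,
and they form a basis of $\cO^\la\otimes\fg^0/\fn^0$. Choose functions $z_i^{(m)}$ of
finite level $h(m)$ with $|z_i-z_i^{(m)}|\leq p^{-m}$. On every rational subset $V'$ of
$\pi_{HT}^{-1}(U)$, Taylor's formula identifies the locally analytic functions with
$$\colim_m\ \cO(V'_{h(m)})\big\langle(z_i-z_i^{(m)})/p^m\big\rangle.$$
So (1) is Tate's acyclicity theorem, and (2) is the Poincar\'e lemma. For (3), cover
$\pi_{HT}^{-1}(U)$ by small rational subsets. By \cite{RC}, the cohomology of (3) is the
higher \v Cech cohomology of the locally analytic functions, which vanishes by the same
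description.
\end{proof}

\subsection{Patching}\label{patching}

Fix $\pi$ of weight $\lambda^\pi$ with $\pi^K\neq0$ and $\rb_\pi\simeq\rb$, and let $\fm$
be its maximal ideal. Fix also an $L$-dominant weight $\kappa$ with
$\kappa_0=\lambda^\pi_0$. Let $S$ be a finite set of places of $F^+$ containing those above
$p$ and above the bad primes. Let $R^{\rm loc}$ be the completed tensor product over $S$ of
the reduced $O$-flat quotients of the polarized lifting rings of $\rb$; see \cite{BG} for
the non-split places.

The Taylor--Wiles argument \cite[\S2.5]{CHT} gives sets $Q_N$ of degree one places, of fixed
cardinality. They satisfy $q_v\equiv1\bmod p^N$, and by the large image hypothesis we may
assume that $\rb(\mathrm{Frob}_v)$ has distinct eigenvalues. Put $s=n|Q_N|$. The $S$-framed
polarized deformation ring with ramification allowed at $S\cup Q_N$ is a quotient of
$$R_\infty=R^{\rm loc}[[y_1,\dots,y_g]],\qquad g=s-[F^+:\Q]\,n(n-1)/2.$$

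Let $K^p_{0,N}\subset K^p$ be the subgroup which is Iwahori at $Q_N$. Let $K_N^p$ be the
kernel of its map to $\Delta_N=\prod_{v\in Q_N}(k(v)^\times\otimes\Z_p)^n$, and put
$\fX_N=\fX_{K_N^pK_p}$. An ordering of the Frobenius eigenvalues defines a maximal ideal
$\fm_N$ of the Hecke algebra enlarged by the $U$-operators at $Q_N$.

\begin{lemm}\label{control}
For \'etale cohomology with coefficients in $k$, and for coherent cohomology of
$\omega^\kappa\otimes k$, the $\fm_N$-part at tame level $K_{0,N}^p$ is isomorphic to the
$\fm$-part at tame level $K^p$. If $H^*(\fX_{K,k},\omega^\kappa)_\fm=0$, then
$H^*(\fX_N,\omega^\kappa)_{\fm_N}=0$.
\end{lemm}

\begin{proof}
We argue as in \cite[\S5]{KT}. Since $q_v=1$ in $k$, the Iwahori--Hecke algebra is
$k[\Z^n\rtimes S_n]$. Since $p>n$, cohomology at spherical level is the space of
$S_n$-invariants. The generalized eigenspace of a regular character of $\Z^n$ is isomorphic
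to the part of the invariants supported on its orbit. This gives the first assertion. (We
choose the $Q_N$ outside a finite set of primes which separates $\fm$ from the other
maximal ideals of tame level $K^p$.) The second follows from the Hochschild--Serre spectral
sequence of the $p$-group $\Delta_N$ and Nakayama's lemma.
\end{proof}

Let $\Pi_N^0$ be the $\fm_N$-part of the completed cohomology of degree $d$ and tame level
$K_N^p$, and let $\Pi_N=\Pi_N^0[1/p]$. By Lemmas \ref{typic} and \ref{control},
\begin{equation}\label{free}
\Pi_N^0\simeq C(I_1\times\Delta_N,O)^e
\end{equation}
with $e$ independent of $N$. For each $m$ take the $K_p\times\Delta$-smooth vectors in the
ultraproduct of the $\Pi_N^0/p^m$. Pass to the limit, dualize, and add the framing
variables, as in \cite{Sc2}. We obtain a module $M_\infty$ with commuting actions of
$G(\Q_p)$, $R_\infty$ and $\End(W)$. Let $S_\infty$ be the ring obtained by adding the
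framing variables to $O[[\Delta]]$. Then:

\begin{itemize}
\item[(P1)] $S_\infty$ acts through $R_\infty$, and $M_\infty$ is finite projective over
$S_\infty[[K_p]]$.
\item[(P2)] $\dim R_\infty=\dim S_\infty+[F^+:\Q]\,n(n+1)/2$.
\item[(P3)] On the patched forms of dominant weight $\lambda'$ and level $K_p$ (resp.\ $I$),
the ring $R_\infty$ acts through its crystalline (resp.\ semistable) quotient of weight
$\nu(\lambda')$. The spherical Hecke operators at $p$ are given by the characteristic
polynomial of Frobenius.
\end{itemize}
The last property holds at each level $N$ by (G1) and \cite{Ki}, and passes to the limit by
\eqref{free}.

In the dual of $M_\infty$, take the $R_\infty$-analytic vectors on which the similitude
factor $\Z_p^\times$ acts by $\kappa_0$. The \emph{patched eigenvariety} $X_p$ is the
schematic support of the dual of their Jacquet module \cite{Em}, for the group
$\prod_v\GL_n(F_v)$. Write $(\mathrm{Spf}\,R_\infty)^{\rm rig}$ as the product of the
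lifting space at $p$ and a space $\fX^p$. We identify a parameter $\delta$ with the
character $\delta_B\cdot(\delta_i\varepsilon^{i-1})_i$ of the torus, where $\delta_B$ is the
modulus character.

\begin{theo}[{\cite[\S3]{BHS1}}]\label{bhs}
The space $X_p$ is reduced, and is a union of irreducible components of
$X_\tri\times\fX^p$. The support of the patched forms of weight $\lambda'$ and level $K_p$
is a union of irreducible components of the crystalline quotient of $R_\infty$.
\end{theo}

The unitary group in \cite{BHS1} is definite, but the proofs use only (P1)--(P3).

\section{Classicality on the patched eigenvariety}\label{class}

We keep the notation of \ref{patching}. Let $r$ be a generic crystalline lift of
$(\rb|_{G_{F_v}})_{v\mid u}$ with weights $\nu(\kappa)$, and let $\delta$ be a refinement
of $r$. In this section we assume that $(r,\delta,y)\in X_p(E)$ for some $y\in\fX^p$.

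The point $\mathfrak x=(r,y)$ of $R_\infty$ defines a point of $S_\infty$, that is, a
character $\chi$ of $\Delta$ and a choice of framings. Let $\Pi$ be the corresponding
$S_\infty$-eigenspace in the dual of $M_\infty$. It is an admissible Banach representation
of $G(\Q_p)$, isomorphic to $C(I_1,E)^e$ over $I_1$. It carries actions of
$\End(W)\otimes R_\infty$ and of $\Gamma$. The action of $\Gamma$ is continuous on
finite-dimensional stable subspaces, because $\Gamma$ is topologically finitely generated.
We define $\Phi$ with this $\chi$, and put $\Pi^\la_\bC=\colim_h\Pi^h\hot\bC$.

\subsection{Patched sheaves}

Choose a Hecke operator $T_N\notin\fm_N$ of tame level $K^p_N$ lying in all the other
maximal ideals of $H^*(X_{K_N^pI_1},k)$. If $H^*(\fX_{K,k},\omega^\kappa)_\fm=0$, we also
require $T_N$ to kill $H^*(\fX_N,\omega^\kappa)$; this is possible by Lemma \ref{control}.

Let $\widehat\cO_N$ be the sheaf $\widehat\cO$ of tame level $K_N^p$. Tame Hecke operators
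act on it with norm at most $1$, and commute with $\cO_\Fl$, $G(\Q_p)$ and $\Gamma$. The
limit $e_N=\lim_mT_N^{m!}$ exists pointwise. Indeed, above a standard affinoid, the fake
Hasse invariants of \cite[proof of Theorem IV.3.1]{Sc1} write $\widehat\cO^+_N/p^m$ as a
colimit of finitely presented Hecke modules over $\cO_C/p^m$, which is a union of finite
rings. The case of rational subsets follows by density.

Thus $e_N$ is an idempotent of norm at most $1$, and $T_N$ is invertible on its image, with
inverse $\lim_mT_N^{m!-1}$. On completed cohomology, $e_N$ is the projector onto the
$\fm_N$-part. It also acts on the automorphic bundles, whose sections are the smooth vectors
of $\widehat\cO_N\otimes\cE^\vee_{\kappa'}$ up to a Tate twist.

\begin{defi}
We denote by $\bO$ and $\bom^{\kappa'}$ the sheaves on $\Fl$ associated with
$$U\mapsto\colim_h\Phi\big(e_N\widehat\cO_N(U)^h\big),\qquad
U\mapsto\colim_h\Phi\big(e_N\,\omega^{\kappa'}(V_{h,N})\hot C\big).$$
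Here $U$ is quasi-compact and $V_{h,N}$ is the corresponding open subset of $X_{K_N^pK_h}$.
\end{defi}

These sheaves are $G(\Q_p)$-equivariant, with a $\bC$-semilinear action of $\Gamma$. Any
sequence of integral Hecke operators of levels $K_N^p$ acts on them. The sheaf $\bO$ is a
module over the inverse image of the algebraic sheaf $\cD$; we pull back algebraic
$\cD$-modules without further mention.

\begin{theo}\label{sheaves}
Let $\kappa'$ be any $L$-dominant weight.
\begin{enumerate}
\item We have $\Ext^i_\cD(\cE_{\kappa'},\bO)=H^i(\Fl,\bom^{\kappa'})(j(\kappa'))$, and this
is a smooth representation of $G(\Q_p)$.
\item The cohomology of $\bO$ is concentrated in degree $d$, and
$H^d(\Fl,\bO)=\Pi_\bC^\la$. The resulting horizontal action of $Z(\fl)$ on $\Pi_\bC^\la$ is
continuous, and commutes with $G(\Q_p)$, $\Gamma$ and $R_\infty$.
\item For $m\neq0$, the group $\Gamma$ acts by $\varepsilon^m$ on no non-zero vector of
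$H^i(\Fl,\bom^{\kappa'})$.
\item If $H^*(\fX_{K,k},\omega^\kappa)_\fm=0$, then $H^i(\Fl,\bom^\kappa)^{K_p}=0$ for all
$i$.
\end{enumerate}
\end{theo}

\begin{proof}
(1) For $U\in\fB$, the complexes of Proposition \ref{pan} are countable colimits of
complexes of Banach modules over $A=\cO(V_{h_0})$, for a fixed large $h_0$. Their analogues
at level $K_N^p$ are obtained by applying $A_N\otimes_A-$. By Proposition \ref{exact} they
stay exact after applying $\Phi$, and then $(e_N)$. So the two presheaves are already
acyclic sheaves on $\fB$, and the Chevalley--Eilenberg complex of
$\cE_{\kappa'}^\vee\otimes\bO$ resolves $\bom^{\kappa'}(j(\kappa'))$. This complex computes
$R\mathcal{H}om_\cD(\cE_{\kappa'},\bO)$, which gives the formula.

Fix a finite $K_p$-stable covering $\cU\subset\fB$ of $\Fl$. It computes the cohomology of
our sheaves, and each \v Cech cochain of $\bom^{\kappa'}$ is fixed by some $K_h$. This
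proves smoothness.

(2) Put $D_N^\bullet=e_N\check C^\bullet(\cU,\widehat\cO_N)$. By the comparison theorem
\cite[Theorem IV.2.1]{Sc1} and Lemma \ref{typic}, its unit ball is almost quasi-isomorphic
to $(\Pi_N^0\hot\cO_C)[-d]$. So Lemma \ref{split} applies to it. By Propositions
\ref{pan}(3) and \ref{exact}, the complex $\check C^\bullet(\cU,\bO)$ is quasi-isomorphic to
$$\colim_h\Phi\big(C^\bullet(K_h,C^{\rm an}(K_h,D_N^\bullet))\big).$$
By Lemma \ref{split}, the equivariant maps
$D_N^\bullet\leftarrow\tau_{\leq d}D_N^\bullet\to(\Pi_N\hot C)[-d]$ induce
quasi-isomorphisms in this expression. By \eqref{free} the higher group cohomology then
vanishes, with a homotopy independent of $N$. We are left with
$\colim_h\Phi((\Pi_N\hot C)^h)$ in degree $d$.

Again by \eqref{free}, the $h$-th term of this colimit is the ultrapower of $\Pi^h\hot C$.
It contains $\Pi^h\hot\bC$, and it maps into $\Pi^{h+1}\hot\bC$ because
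$\Pi^h\to\Pi^{h+1}$ is compact. So the colimit is $\Pi^\la_\bC$. This identification does
not depend on $\cU$, and it is compatible with the embeddings of both sides in
$\Phi(\Pi_N\hot C)$. It is therefore equivariant for $G(\Q_p)$, for $\Gamma$, and for
sequences of Hecke operators.

All maps above are bounded at each stage $h$, and so are the primitives. Hence $Z(\fl)$,
which acts on cochains by invariant differential operators, acts continuously. Finally,
every element of $R_\infty$ acts on $\Pi$ as a sequence of Hecke operators: at level $N$,
choose an operator which agrees with it on $(\Pi_N^0/p^N)^{K_N}$. So $R_\infty$ commutes
with $Z(\fl)$.

(3) Let $g_1,\dots,g_l$ be topological generators of $\Gamma$. By Tate,
$H^0(\Gamma,C(-m))=H^1(\Gamma,C(-m))=0$. So the map
$c\mapsto(g_ic-\varepsilon^m(g_i)c)_i$ is a closed embedding $C\to C^l$, and it has a
continuous $E$-linear retraction $\sigma$. The \v Cech complexes of $\omega^{\kappa'}$ and
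the $e_N$ are defined over $E$. So $1\otimes\sigma$ induces a retraction of the map
$(g_i-\varepsilon^m(g_i))_i$ on $\check C^\bullet(\cU,\bom^{\kappa'})$, and hence on its
cohomology.

(4) Fix $h$ such that all members of $\cU$ come from level $K_h$. For an open subset $Z$ of
the formal completion of $\fX_N$, consider the \v Cech complex of $\omega^\kappa$ on the
preimage of $Z$ in $X_{K_N^pK_h}$, for the covering induced by $\cU$. Let
$\mathcal F^\bullet_N(Z)$ be the subcomplex of integral $K_p$-invariant cochains. The
$\mathcal F_N^j$ are $p$-adically complete quasi-coherent sheaves, pulled back from $\fX_K$.
Hecke correspondences are finite \'etale on the integral models and preserve $\cU$. So the
two maps
$$H^i(\mathcal F_N^\bullet(\fX_N))\longrightarrow\mathbb H^i(\fX_N,\mathcal F_N^\bullet)
\longleftarrow H^i(\fX_N,\omega^\kappa)$$
commute with $T_N$.

We claim that their kernels and cokernels are killed by a uniform power of $p$. Compute them
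with a fixed finite affine covering of $\fX_K$. At tame level $K^p$, the augmented rows and
columns of the double \v Cech complex are exact after inverting $p$, by Tate's theorem and
Galois descent. By the open mapping theorem their cohomology is killed by some $p^c$. They
are finite sums of complexes of modules over fixed affinoid algebras, up to taking
invariants under $K_p/K_h$. Proposition \ref{unifproj} then transfers the bound to all $N$.

Now $T_N$ kills $H^i(\fX_N,\omega^\kappa)$ and is invertible on
$e_N\mathcal F_N^\bullet(\fX_N)$. So the cohomology of the latter complex is killed by a
uniform power of $p$. By Lemma \ref{split}, the complex
$\Phi(e_N\mathcal F^\bullet_N(\fX_N)\hot C)=\check C^\bullet(\cU,\bom^\kappa)^{K_p}$ is
exact.
\end{proof}

\subsection{The horizontal action}

Let $B^u$ be the unipotent radical of $B$. For a character $\lambda'$ of $T(\Z_p)$, let
$\Pi(\lambda')$ be the space of $B^u(\Z_p)$-invariant vectors of $\Pi^\la$ on which
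$T(\Z_p)$ acts by $\lambda'$. This is the patched space of overconvergent forms of weight
$\lambda'$.

By (P1), Coleman's theory applies to it \cite{Em,BHS1}. The normalized Hecke operator $U_p$
of a strictly dominant element is compact on the $h$-analytic vectors. Given $\mu$, the
spaces $\Pi(\lambda')^{\leq\mu}$ of slope at most $\mu$ are the fibres of a finite
projective $\cO(\Omega)$-module $\mathcal S\subset\Pi^h\hot\cO(\Omega)$, for a small
polydisc $\Omega$ around $\lambda$ with $\lambda'_0$ fixed. This module does not depend on
large $h$, and its formation commutes with extension of scalars to $\bC$.

The ring $R_\infty$ generates a finite $\cO(\Omega)$-subalgebra $A_\Omega$ of
$\End(\mathcal S)$. Let $\Theta_\tau\in M_n(A_\Omega\hot C)$ be the Sen operators of the
local Galois representations over $A_\Omega$. A matrix $\xi\in M_n$ acts on $W$ as a
derivation of the factor $\bigwedge^{a_\tau}$; we denote this endomorphism by $[\xi]_\tau$.

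\begin{prop}\label{sen}
For all $\tau$ and all $m\geq1$, the element $\sum_{i\leq a_\tau}x_{\tau,i}^m$ of $Z(\fl)$
acts on $\Pi(\lambda)^{\leq\mu}\otimes\bC$ as $[\Theta_\tau^m]_\tau$.
\end{prop}

\begin{proof}
By Theorem \ref{sheaves}(2), both operators are endomorphisms of the projective module
$\mathcal S\hot\bC$. It suffices to compare them at a Zariski dense set of weights
$\lambda'$.

Let $J=(J_\tau)$ run through the families of subsets of $\{1,\dots,n\}$ with
$|J_\tau|=a_\tau$. Put $\nu_J=\sum_\tau\sum_{i\in J_\tau}\nu(\lambda')_{\tau,i}$. We take
$\lambda'$ algebraic and sufficiently dominant, with the $\nu_J$ pairwise distinct. By the
small slope criterion \cite[\S4.4]{Em}, the space $\Pi(\lambda')^{\leq\mu}$ is contained in
the finite-dimensional space $H=\Hom_I(V_{\lambda'},\Pi)$. We may assume $H\ne0$.

On the forms of weight $\lambda'$ and level $K_N^pI$, the character $\psi_{\mathbb T}$
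restricts to $\varepsilon^c$ on inertia, with $c$ depending only on $\lambda'$. By Lemma
\ref{typic} and (P3), the $\Gamma$-module $H$ is Hodge--Tate with Sen operator
$c+\sum_\tau[\Theta_\tau]_\tau$, and $\Theta_\tau$ is diagonalizable with eigenvalues
$\nu(\lambda')_{\tau,i}$. Thus $H\otimes C=\bigoplus_JH_J$, where each $H_J$ is non-zero and
is spanned by vectors on which $\Gamma$ acts by $\varepsilon^{c+\nu_J}$. On $H_J$ the
operator $[\Theta_\tau^m]_\tau$ is the scalar
$\sum_{i\in J_\tau}\nu(\lambda')_{\tau,i}^m$.

On the other hand, let $\kappa_J$ be the $L$-dominant weight with $\kappa_{J,0}=\lambda'_0$
such that $\nu(\kappa_J)$ is the rearrangement of $\nu(\lambda')$ with the entries indexed
by $J$ in the first blocks. By Kostant's theorem, $\Loc(V_{\lambda'})$ is a direct sum of
shifts of the $\cE_{\kappa_J}$. By Theorem \ref{sheaves}(1) and (2), there are integers
$i_J$ such that
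$$\Hom_\fg(V_{\lambda'},\Pi^\la_\bC)=\bigoplus_JH^{i_J}(\Fl,\bom^{\kappa_J})(c'+\nu_J).$$
Here $c'$ is independent of $J$, and $Z(\fl)$ acts on the summand of index $J$ through
$\kappa_J$.

By Theorem \ref{sheaves}(3), $H_J$ lies in the summand of an index $J'$ with
$c'+\nu_{J'}=c+\nu_J$. So translation by $c-c'$ preserves the finite set $\{\nu_J\}$. Hence
$c=c'$ and $J'=J$, and the two operators agree on $H_J$.
\end{proof}

\subsection{The classicality theorem}

\begin{theo}\label{main}
Let $r$ be a generic crystalline lift with weights $\nu(\kappa)$, and let $\delta$ be a
refinement of $r$. If $(r,\delta)$ lies in the image of $X_p\to X_\tri$, then
$H^*(\fX_{K,k},\omega^\kappa)_\fm\neq0$.
\end{theo}

Write the character attached to $\delta$ as $\lambda\cdot\delta_{\rm sm}$, with
$\delta_{\rm sm}$ unramified. For a smooth representation $H$ of $B(\Q_p)$ over $\bC$, let
$\mathcal J(H)$ be the localization at $\delta_{\rm sm}$ of $(H_{B^u(\Q_p)})^{T(\Z_p)}$. The
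functor $\mathcal J$ is exact. For a finitely generated $(\fg,B)$-module $\mathsf M$, put
$$\mathcal J\langle\mathsf M\rangle=\mathcal J\big(\Hom_\fg(\mathsf M,\Pi_\bC^\la)\big).$$
By Riesz theory for $U_p$, the space $\mathcal J\langle\mathsf M(\lambda')\rangle$ is the
generalized eigenspace of $\lambda'\delta_{\rm sm}$ in $\Pi(\lambda')$, tensored with $\bC$.
In particular it is finite-dimensional.

Since $\Pi_\bC^\la\simeq C^\la(I_1,\bC)^e$, the Poincar\'e lemma along $B$ gives
\begin{equation}\label{ext}
\Ext^i_\fg(\mathsf M(\lambda'),\Pi_\bC^\la)=
H^i(\mathfrak b,\Pi_\bC^\la\otimes\lambda'^{-1})=0\qquad(i>0).
\end{equation}
The same vanishing holds for the module $\mathsf P$ of Proposition \ref{clifford}.

The horizontal action defines an operator $\partial$ of square zero on
$\mathcal J\langle\mathsf P\rangle_\kappa\otimes\mathbb S^\vee$. The theorem follows at once
from the next two propositions.

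\begin{prop}
If $H^*(\fX_{K,k},\omega^\kappa)_\fm=0$, then $\partial$ is exact on
$\mathcal J\langle\mathsf P\rangle_\kappa\otimes\mathbb S^\vee$.
\end{prop}

\begin{proof}
Call a $B(\Q_p)$-module \emph{negligible} if it is a finite successive extension of smooth
modules killed by $\mathcal J$. These modules form a Serre subcategory, and $\mathcal J$
kills its smooth objects.

The principal series attached to $\delta_{\rm sm}$ is irreducible, since
$\varphi_i/\varphi_j\neq q_v$. So a smooth representation $H$ of $G(\Q_p)$ with
$\mathcal J(H)\neq0$ has a spherical subquotient, and $H^{K_p}\ne0$. By Theorem
\ref{sheaves}(1) and (4), all the groups $\Ext^i_\cD(\cE_\kappa,\bO)$ are negligible.

For a coherent $B$-equivariant $\cD_Y$-module $\mathcal M$, put
$\bH^i(\mathcal M)=\Ext^i_\cD(R\varpi_*\mathcal M,\bO)$. These groups vanish for large
$|i|$, because $\cD$ has locally finite global dimension and $\Fl$ has finite cohomological
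dimension. Let $\mathcal X=\Xi\otimes\mathbb S$, and let $\mathcal Z$ and $\mathcal B$ be
the kernel and the image of $\partial$ on $\mathcal X$. By \eqref{push}, Theorem
\ref{sheaves}(2) and \eqref{ext}, we have $\bH^i(\mathcal X)=0$ for $i\neq d$, and
$$\bH^d(\mathcal X)=\Hom_\fg(\mathsf P,\Pi_\bC^\la)_\kappa\otimes\mathbb S^\vee.$$

We now work modulo negligible modules. By Proposition \ref{clifford}(3), the restriction
$\bH^i(\mathcal Z)\to\bH^i(\mathcal B)$ is an isomorphism for all $i$. The exact sequence
$0\to\mathcal Z\to\mathcal X\to\mathcal B\to0$ then gives
$\bH^i(\mathcal B)\simeq\bH^{i+1}(\mathcal B)$ for $i\neq d-1,d$. Since these groups vanish
for large $|i|$, we get $\bH^i(\mathcal B)=0$ for $i\neq d$. So the sequence
$$0\to\bH^d(\mathcal B)\to\bH^d(\mathcal X)\to\bH^d(\mathcal Z)\to0$$
is exact.

The operator $\partial$ is the composite
$\bH^d(\mathcal X)\to\bH^d(\mathcal Z)\simeq\bH^d(\mathcal B)\to\bH^d(\mathcal X)$. Its
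homology is therefore negligible. It is also smooth, so it is killed by $\mathcal J$.
\end{proof}

\begin{prop}
The operator $\partial$ is not exact on
$\mathcal J\langle\mathsf P\rangle_\kappa\otimes\mathbb S^\vee$.
\end{prop}

\begin{proof}
Since $R_\infty$ commutes with $\partial$, we may pass to the generalized eigenspace of
$\mathfrak x$. By Theorem \ref{bhs} and Lemma \ref{local}(2), we have
$\mathcal J\langle\mathsf M(\lambda')\rangle_{\mathfrak x}=0$ for the weights
$\lambda'\neq\lambda$ of Proposition \ref{clifford}(1). By \eqref{ext}, restriction is
therefore an isomorphism
$$\mathcal J\langle\mathsf P\rangle_{\mathfrak x}\simeq
\mathcal J\langle\mathsf M(\lambda)\rangle_{\mathfrak x},$$
compatible with $Z(\fl)$.

The right-hand side is non-zero, because $(r,\delta,y)\in X_p$. By Theorem \ref{bhs}, the
local lifting ring and the torus act on it through an Artinian quotient $A$ of the local
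ring of $X_\tri$ at $(r,\delta)$. The weights are constant over $A$, since $T(\Z_p)$ acts by
$\lambda$. Using the action of $\End(W)$, we write this space as $W\otimes_OH$, where $H$ is
a non-zero finite $A\otimes\bC$-module.

Decompose $(A\otimes C)^n=\bigoplus_hD_{\tau,h}$ into the blocks of Lemma \ref{local}(3).
The centre $Z(\fg)$ acts by scalars. By Proposition \ref{sen}, the generalized
$\kappa$-eigenspace of $Z(\fl)$ is therefore
\begin{equation}\label{tensor}
\Big(\bigotimes_\tau\bigotimes_{i\leq a_\tau}D_{\tau,\nu(\kappa)_{\tau,i}}\Big)
\otimes_{A\otimes C}H.
\end{equation}
The integers $\nu(\kappa)_{\tau,i}$ with $i\leq a_\tau$ are distinct. So, by Hensel's lemma,
the power sums determine the individual operators: $x_{\tau,i}$ acts as $\Theta_\tau$ on the
factor of index $(\tau,i)$.

We also have $\prod_i(X-x_{\tau,i})=\prod_i(X-\nu(\kappa)_{\tau,i})$. Hence $t_{\tau,i}=0$
if the weight $\nu(\kappa)_{\tau,i}$ is simple, and $t_{\tau,i'}=-t_{\tau,i}$ if
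$i\leq a_\tau<i'$ carry the same weight. Index the double weights by $j$. Let $E_j$ be the
matrix $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ acting on the
corresponding factor of \eqref{tensor}. We obtain
$$\partial=\sum_j\beta_jE_j\otimes c'_j,\qquad\beta_j\in\fm_A\otimes C,\quad
c'_j\in\End(\mathbb S^\vee).$$

Form a pure tensor as follows. Take the second basis vector in each factor of rank two, a
basis vector in each factor of rank one, a non-zero vector of $H$ killed by $\fm_A$, and a
non-zero vector of $\mathbb S^\vee$. This tensor is killed by every $\beta_j$, so it is a
cycle. It does not lie in $\sum_j\operatorname{im}E_j$, so it is not a boundary.
\end{proof}

The hypothesis of Theorem \ref{main} can be checked in regular weight.

\begin{coro}\label{crit}
Let $r$ be a generic crystalline lift with weights $\nu(\kappa)$, with a refinement
$\delta$. Let $r'$ be a generic point of the component of the crystalline lifting space
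containing $(\rho_\pi|_{G_{F_v}})_{v\mid u}$, with a refinement $\delta'$. If $(r,\delta)$
and $(r',\delta')$ lie on the same irreducible component of $X_\tri$, then
$H^*(\fX_{K,k},\omega^\kappa)_\fm\neq0$.
\end{coro}

\begin{proof}
The support of the patched forms of weight $\lambda^\pi$ contains the point of $\pi$. By
Theorem \ref{bhs} it contains a point $(r',y)$. By (P3) and genericity, the eigenspace at
that point contains the tensor product of $V_{\lambda^\pi}$ with an irreducible unramified
principal series. Taking Jacquet modules gives $(r',\delta',y)\in X_p$. Since $X_\tri$ is
smooth at $(r',\delta')$, Theorem \ref{bhs} gives $(r,\delta,y)\in X_p$.
\end{proof}

\section{The case of potentially diagonalizable lifts}\label{pd}

Let $\pi_0$ be a cohomological automorphic representation of $G$ with
$\rb_{\pi_0}\simeq\rb$, such that $\rho_{\pi_0}$ is potentially diagonalizable above $p$.
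Let $\cC$ be a component of the space of crystalline lifts of weights $\nu(\kappa)$ which
contains a potentially diagonalizable point. We construct the data of Corollary \ref{crit}.
From now on $S$ contains the bad places of $\pi_0$.

\subsection{Base change}

Choose a solvable CM extension $F'/F$, linearly disjoint from the field cut out by $\rb$ and
$\zeta_p$, with the following properties.
\begin{itemize}
\item The extension $F'/F'^+$ is unramified at all finite places and split above $S$, and
$4$ divides $[F'^+:\Q]$.
\item The representation $\rb$ is trivial at the places of $F'$ above $p$.
\item The crystalline component $\cC'$ containing the restriction of $\cC$ contains a sum
$r_0$ of crystalline characters.
\end{itemize}
Primes will denote objects over $F'$. After twisting the characters by residually trivial
unramified characters, we may assume that $r_0$ is $\varphi$-generic. Choose $r\in\cC$ such
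that $r$ and $r|_{F'}$ are generic, and choose a refinement $\delta$ of $r$.

Above the $\varphi$-generic locus of $\cC'$, the refinements form a finite \'etale cover. Its
connected component through $(r,\delta)|_{F'}$ is irreducible. It maps into $X'_\tri$,
because the generic points are dense in it. It contains $(r_0,\delta_0)$ for some refinement
$\delta_0$ of $r_0$. So $(r_0,\delta_0)$ lies on the unique irreducible component
$\mathcal Y'$ of $X'_\tri$ through $(r,\delta)|_{F'}$.

A theorem of Wu \cite{Wu}, extending \cite{BHS2} to irregular weights, states that the
trianguline variety is locally irreducible at every point with integral weights at which no
$\delta_i/\delta_j$ with $i\neq j$ is algebraic or $\varepsilon$ times algebraic. Hence
$(r_0,\delta_0)$ lies on no other component.

Write $r_0=\bigoplus\eta_i$, in the order of the Frobenius eigenvalues of $\delta_0$. Then
$\delta_0$ is obtained from $\eta=(\eta_i)$ by putting the weights in non-increasing order.
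Let $\mathcal P$ be the connected component containing $\eta$ of the space of $n$-tuples of
residually trivial characters; it is an open polydisc. Choose a crystalline point
$\eta^1\in\mathcal P$ with strictly decreasing weights such that $r_1=\bigoplus\eta^1_i$ is
$\varphi$-generic.

\subsection{Automorphic components}

At each place of $S$ prime to $p$, choose an irreducible component of the lifting ring
containing $\rho_{\pi_0}$, and let $\mathcal T$ be their product. Define $\mathcal T'$ in the
same way over $F'$. Pure points are smooth \cite[Lemma 1.3.2]{BLGGT}, so $\mathcal T'$ is
unique and $\mathcal T$ restricts into it.

By \cite[Theorem 4.4.1]{BLGGT}, $\rb|_{G_{F'}}$ has an automorphic lift lying on
$\mathcal T'$ and on the crystalline component of $r_1$. Let $M'_\infty$ and $X'_p$ be the
patched module and the patched eigenvariety of \cite{BHS1}, for the definite unitary group
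over $F'^+$, at a tame level where this lift occurs. Theorem \ref{bhs} holds for them.

Call a point of $X'_\tri$ \emph{automorphic} if its product with $\mathcal T'$ and with the
polydisc of patching variables lies in $X'_p$. If an automorphic point lies on only one
irreducible component, then all points of that component are automorphic.

\begin{lemm}\label{auto}
All points of $\mathcal Y'$ are automorphic.
\end{lemm}

\begin{proof}
The point $(r_1,\eta^1)$ is automorphic, by the argument of Corollary \ref{crit}. It lies in
the regular locus, so it is smooth. The map $\eta'\mapsto(\bigoplus\eta'_i,\eta')$ sends the
irreducible space $\mathcal P$ into $X'_\tri$. Hence $(r_0,\eta)$ is automorphic.

The characters of the torus attached to $\eta$ and $\delta_0$ have the same smooth part.
Their weights $\lambda_\eta$ and $\lambda_{\delta_0}$ are linked, and
$\nu(\lambda_{\delta_0})$ is non-increasing, so
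$\mathsf M(\lambda_\eta)\subset\mathsf M(\lambda_{\delta_0})$. Since $M'_\infty$ is
projective, the analogue of the functor
$\mathsf M\mapsto\mathcal J\langle\mathsf M\rangle_{\mathfrak x}$ is exact on the modules of
category $\cO$ with integral weights, at every point $\mathfrak x$
\cite[\S5.2]{BHS2}, \cite{Wu}. As it is non-zero on $\mathsf M(\lambda_\eta)$, it is non-zero
on $\mathsf M(\lambda_{\delta_0})$. So $(r_0,\delta_0)$ is automorphic, and it lies only on
$\mathcal Y'$.
\end{proof}

The variety $X_\tri$ is smooth over the weight space at $(r,\delta)$. So there are points
$(r',\delta')$ arbitrarily close to it, where $r'$ is generic crystalline with regular
weights $\nu(\lambda')$, $\delta'$ is a refinement with the same slopes as $\delta$, and
$\lambda'$ is as dominant as we wish. Fix such a point on the component of $(r,\delta)$. We
take it such that $r'|_{F'}$ is generic and $(r',\delta')|_{F'}$ is a point of small slope
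of $\mathcal Y'$.

\begin{prop}\label{lift}
There is an automorphic representation $\pi$ of $G$, unramified at $p$, with
$\rb_\pi\simeq\rb$ and $\lambda^\pi_0=\kappa_0$, such that $\rho_\pi$ lies above $u$ on the
crystalline component of $r'$.
\end{prop}

\begin{proof}
By Lemma \ref{auto} and the small slope criterion, $r'|_{F'}$ occurs in the patched forms of
weight $\lambda'$, above every point of $\mathcal T'$. By genericity these forms may be
taken spherical. Their support therefore contains the whole component of the crystalline
quotient of $R'_\infty$ defined by $r'|_{F'}$ and $\mathcal T'$. That component is thus
finite over $S'_\infty$. Let $R'$ be the polarized deformation ring of $\rb|_{G_{F'}}$ with
these local conditions. Reducing modulo the augmentation ideal of $S'_\infty$, we see that
$R'$ is finite over $O$ and that its $\overline\Q_p$-points are automorphic.

We now use the method of Khare--Wintenberger. Let $R$ be the polarized deformation ring of
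$\rb$ defined by $\mathcal T$ and by the crystalline component of $r'$. It is finite over
$R'$ \cite[Lemma 1.2.3]{BLGGT}. Since the weights of $r'$ are regular, it has dimension at
least $1$ \cite{BG}. So it has a $\overline\Q_p$-point $\rho$. This point is automorphic over
$F'$, hence over $F$ by solvable descent \cite[Lemma 2.2.2]{BLGGT}.

At a place where $D$ ramifies, $\rho$ and $\rho_{\pi_0}$ are smooth points of the same
component. They have the same restriction to inertia \cite[Lemma 1.3.4]{BLGGT}, so the local
component of $\rho$ is square-integrable. We conclude by (G2).
\end{proof}

\subsection{Classicality}

\begin{theo}
Assume that $\rb$ has large image, and that it comes from a cohomological automorphic
representation of $G$ whose Galois representation is potentially diagonalizable above $p$.
Let $\kappa$ be $L$-dominant. If each $\rb|_{G_{F_v}}$ with $v\mid u$ has a potentially
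diagonalizable crystalline lift with weights $\nu(\kappa)$, then
$H^*(\fX_{K^pK_p,k},\omega^\kappa)_\fm\neq0$ for some $K^p$ and some $\fm$ attached to $\rb$.
\end{theo}

\begin{proof}
Take $\pi$ as in Proposition \ref{lift}, its maximal ideal $\fm$, and any neat $K^p$ such
that $\pi^{K^pK_p}\neq0$. The points $(r,\delta)$ and $(r',\delta')$ satisfy the hypotheses
of Corollary \ref{crit}.
\end{proof}

\end{document}
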